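\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{globtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Tight Tradeoffs Between Static and Adaptive Resilience\\ for Coin Flipping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In collective coin flipping, $n$ players use a broadcast channel to produce a common random bit, while a computationally unbounded adversary controls some of them. Leader election withstands $\Omega(n)$ corruptions made in advance (\emph{static}), but not one corruption made during the execution (\emph{adaptive}). Majority withstands $\Theta(\sqrt n)$ corruptions of either kind. We determine, up to constant factors, how far a single protocol can combine these guarantees.

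We first show that every protocol resilient to $s\le n/3$ static corruptions can be forced to \emph{either} outcome, with certainty, by $O(\frac ns\log\frac ns)$ adaptive corruptions in expectation. This holds for any number of rounds and any message length. In particular, a constant number of adaptive corruptions breaks every protocol with linear static resilience; the previous general bound was $\widetilde O(\sqrt n)$. We then construct a protocol showing that the logarithm is necessary. The best adaptive resilience compatible with static resilience $s$ is $\Theta(\min\{\sqrt n,\frac ns\log\frac ns\})$.

We next consider one adversary who makes both $s$ static and $a$ adaptive corruptions, and show that the threshold for coin flipping is $a(a+s)=\Theta(n)$. Finally, we show that full-information Byzantine agreement against $\Omega(n)$ static and $a$ strongly adaptive corruptions requires $\Omega(a/\log a)$ rounds.
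\end{abstract}

\section{Introduction}

Many fault-tolerant algorithms need a random bit that all participants share and that no small group controls. Producing one is the task of \emph{collective coin flipping}. We consider it in the \emph{full information model} of Ben-Or and Linial \cite{BL85}. There are $n$ players with private randomness, every message is broadcast, and an adversary of unlimited computational power chooses the messages of the players it has corrupted. Those players are \emph{bad} and the others are \emph{good}. A protocol is \emph{resilient} against a class of adversaries if both outcomes keep constant probability under every adversary in the class.

What can be achieved depends on when the corruptions are made. A \emph{static} adversary makes them before the protocol starts. An \emph{adaptive} adversary may corrupt a player at any time, based on the messages sent so far. The two adversaries have been studied largely in isolation, and the best protocols against them look nothing alike. A designer who does not know which one will appear would want a single protocol that does well against both. We determine to what extent this is possible.

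\subsection{Related Work}

We begin with static adversaries. In one round, the function of Ajtai and Linial \cite{AL93} is resilient to $\Omega(n/\log^2n)$ bad players. With more rounds, one can elect a leader and let it flip the coin. This gives linear resilience \cite{AN93}, up to $(1/2-\eps)n$ \cite{BN00}, in $\log^*n+O(1)$ rounds \cite{RZ01,Fei99}. On the lower bound side, $n/2$ bad players cannot be tolerated \cite{Sak89}, and $O(n/\log n)$ control any one-round protocol with one-bit messages \cite{KKL88}. Chattopadhyay, Gurumukhani, Ringach and Servedio \cite{CGRS25}, improving on \cite{RSZ02}, proved the bound $O(n/\log^{(k)}n)$ for $k$ such rounds. A sublinear bound for one round of arbitrarily long messages appears in \cite{CG26}.

Against adaptive adversaries, majority is resilient to $\Omega(\sqrt n)$ corruptions, and Ben-Or and Linial conjectured that this is optimal. Following work on restricted protocols \cite{LLS89,GKP15,KKR18}, Haitner and Karidi-Heller \cite{HK20} proved the conjecture up to polylogarithmic factors.

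Much less is known about how the two notions interact. Dodis \cite{Dod00} pointed out that the known protocols with optimal static resilience all fail against one adaptive corruption, and ruled out beating majority by using them as black boxes. He also exhibited a product threshold for random sources subject to both a small bias in every step and a few arbitrary interventions \cite{Dod01}. This is the closest precedent for Theorem~\ref{g:mixed} below. None of these results excludes a protocol with static resilience $n/3$ and adaptive resilience $\Omega(\sqrt n)$.

For synchronous Byzantine agreement with full information, $O(\log n)$ expected rounds suffice against $(1/3-\eps)n$ static corruptions \cite{GPV06}, and also against $\sqrt n$ adaptive ones \cite{DP25}. Efron \cite{Efr26}, building on \cite{CMS89,EMM20,HK20}, proved a lower bound of $\Omega(t^2/(n\log n))$ rounds against $t$ \emph{strongly} adaptive corruptions, which may be made after seeing a player's current coins.

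\subsection{Our Results}

Our results concern the two adversaries acting separately, the two acting together, and Byzantine agreement.

\subsubsection{Optimal bounds for separate adversaries}

Our main result gives the whole tradeoff.

\begin{globtheorem}[Informal version of Corollaries~\ref{cor:separate} and \ref{cor:mixed} and Theorem~\ref{thm:tournament}]\label{g:main}
Let $1\le s\le n/3$. Among coin flipping protocols resilient to $s$ static corruptions, the best possible adaptive resilience is, up to rounding,
\[
\Theta\Big(\min\Big\{\sqrt n,\ \frac ns\log\frac ns\Big\}\Big).
\]
\end{globtheorem}

So the weakness noted by Dodis is unavoidable: every protocol with linear static resilience falls to $O(1)$ adaptive corruptions, whether or not it elects a leader. At the other end, majority can be improved. Some protocol matches its adaptive resilience up to a constant and withstands $\Omega(\sqrt n\log n)$ static corruptions.

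The lower bound comes from an inequality that holds for every event in every protocol, and that does not depend on the number of players or rounds.

\begin{globtheorem}[Informal version of Theorem~\ref{thm:dichotomy}]\label{g:dichotomy}
Suppose that an event $E$ keeps probability at least $\alpha$ when a random $\beta$-fraction of the players tries to prevent it. Then an adaptive adversary can force $E$ with probability $1$ using $O\big(\frac1\beta\log\frac1\beta\cdot\log\frac1\alpha\big)$ corruptions in expectation.
\end{globtheorem}

\subsubsection{Optimal bounds for combined adversaries}

When one adversary holds both budgets, the logarithm disappears.

\begin{globtheorem}[Informal version of Corollary~\ref{cor:mixed} and Theorem~\ref{thm:groups}]\label{g:mixed}
Against an adversary who makes $s$ static and $a\ge1$ adaptive corruptions, resilient coin flipping is possible if $a(a+s)\le cn$ and impossible if $a(a+s)\ge Cn$. Here $c$ and $C$ are positive constants.
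\end{globtheorem}

The case $s=0$ recovers the theorem of \cite{HK20}, without the polylogarithmic loss.

\subsubsection{Improved lower bounds for Byzantine agreement}

Static corruptions similarly amplify adaptive ones in Byzantine agreement.

\begin{globtheorem}[Informal version of Theorem~\ref{thm:ba}]
Let $a\le s$. Full-information Byzantine agreement against $s$ static and $a$ strongly adaptive corruptions requires $\Omega(as/(n\log n))$ rounds. If $s=\Omega(n)$, it requires $\Omega(a/\log a)$ rounds.
\end{globtheorem}

The case $a=s$ is the theorem of \cite{Efr26}. For $s=n/4$ and $a=\sqrt n$, either budget alone can be handled in $O(\log n)$ rounds, but together they force $\Omega(\sqrt n/\log n)$ rounds.

\section{Proof Overview}

\subsection{Biasing Statically Resilient Protocols}

To force $E$, an adaptive adversary might try to reproduce the honest execution conditioned on $E$. This can be expensive. For majority, it has to tilt every player a little, at a cost of about $\sqrt n$ corruptions. However, many small tilts are exactly what a random static coalition can supply.

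We therefore construct two adversaries together. The static one opposes $E$. The adaptive one reproduces \emph{the static adversary's execution, conditioned on $E$}. Wherever the static adversary can afford to, it tilts a message by just enough to cancel the conditioning, and there the adaptive adversary has nothing to do.

Following \cite{HK20}, we corrupt players at random and let them deviate gently, so that the transcript does not identify them. We describe such an attack by a \emph{ledger}, which records the probability that each player is good given the transcript. This is the viewpoint of the splitting lemma for repeated games \cite{AM95}. A ledger that is a martingale needs no adaptive corruptions. In general, its downward drift is the expected number of them.

Let $k$ and $h$ be a player's entries in the static and adaptive ledgers. Our main idea is to keep the pair $(k,h)$ on one fixed curve. Brouwer's theorem provides ledgers on this curve that are related by conditioning. We choose the curve $h=1-c(k)$ so that the drift of $h$ at each message is at most $O(1/\sigma)$ times the divergence between the two executions at that message. This leads to the equation $c''=(1+c')/\sigma$. Its solution climbs from $0$ to $1$ over an interval of length about $\sigma\log(1/\sigma)$, and this length is the density $\beta$ that the static adversary needs. The total divergence is at most $\ln(1/\alpha)$, which gives Theorem~\ref{g:dichotomy}. A symmetric curve gives the lower bound in Theorem~\ref{g:mixed}.

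\subsection{Constructing Protocols That Gain a Logarithm}

We place $N$ players in knockout tournaments of depth $L$ whose matches are decided by coin tosses. A player at level $\ell$ may \emph{cash out}, adding $2^\ell$ to a total and leaving the game. Good players do so with probability $2^{-\ell-1}$. Every level then contributes variance $\Theta(N)$, so the total fluctuates by $\sqrt{NL}$.

A bad player reaches level $\ell$ with probability about $2^{-\ell}$ and can cash out only once, so it is worth $O(1)$. Hence a random $\beta$-fraction of the players is harmless when $\beta N\ll\sqrt{NL}$. An adaptive adversary can easily raise the total, but lowers it by only $O(1)$ per corruption. With $N\approx L/\beta^2$ and $L\approx\log(1/\beta)$, lowering it takes $\frac1\beta\log\frac1\beta$ corruptions. A preliminary majority vote decides which outcome a low total stands for.

\paragraph{Organization.} Section~\ref{sec:prelim} gives definitions and the results we cite. Section~\ref{sec:couple} constructs the two adversaries, and Section~\ref{sec:bias} derives our coin flipping lower bounds. The matching protocols are in Section~\ref{sec:construct}. Section~\ref{sec:ba} treats Byzantine agreement, and Section~\ref{sec:open} lists open problems.

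\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Terminology}

We write $\log$ for the binary logarithm and $y_+=\max\{y,0\}$. A \emph{$\beta$-random set} contains each player independently with probability $\beta$. The divergence of $p$ from $q$ is $D(p\|q)=\sum_xp_x\ln(p_x/q_x)$.

\subsection{Probability}

\begin{claim}\label{cl:maj}
Let $m$ be odd, $t\in\mathbb N$ and $o\in\{0,1\}$. With probability at least $1/2-t/\sqrt m$, the majority of $m$ uniform bits is $o$ and remains $o$ after any $t$ of them are changed.
\end{claim}

This holds because every point probability of $\mathrm{Bin}(m,1/2)$ is at most $1/\sqrt m$.

\begin{claim}[Berry--Esseen]\label{cl:be}
Let $X$ have variance $V$ and be a sum of independent random variables, each always within $M$ of its mean. The distribution function of $(X-\E X)/\sqrt V$ is everywhere within $M/\sqrt V$ of that of a standard Gaussian.
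\end{claim}

\subsection{Protocols and Adversaries}

\begin{definition}[Protocol]
A \emph{protocol} on $n$ players is a finite rooted tree. Every internal node $v$ has a \emph{speaker} in $[n]$ and a distribution $P_v$ of full support on its children. An execution walks from the root to a leaf. A good speaker draws the next node from $P_v$, and for a bad speaker the adversary picks any child. An \emph{event} is a set of leaves. In a \emph{coin flipping} protocol the leaves are labeled by bits, and in a \emph{leader election} protocol by players.
\end{definition}

As usual (see \cite{HK20}), this covers protocols with private state, by letting $P_v$ be the law of the next message given the transcript. It covers asynchronous rounds with many speakers by putting those speakers in order.

\begin{definition}[Resilience]
An adversary makes \emph{static} corruptions before the execution. It may make \emph{adaptive} corruptions at any node, before the message at that node is drawn. An \emph{$(s,a)$-adversary} always makes at most $s$ static and $a$ adaptive corruptions. A coin flipping protocol is \emph{$(s,a,\gamma)$-resilient} if each outcome has probability at least $\gamma$ under every $(s,a)$-adversary.
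\end{definition}

For a distribution $Q$ on leaves, $Q(v)$ denotes the probability of passing through $v$, and $Q_v$ the conditional law of the next node. The chain rule states that
\begin{equation}\label{eq:chain}
D(Q\|R)=\sum_vQ(v)\,D(Q_v\|R_v).
\end{equation}

Our constructions use two known leader election protocols.

\begin{theorem}\label{thm:leader}
There are constants $\gamma_0,C_0>0$ for which the following hold.
\begin{enumerate}
\item \cite{BN00,RZ01,Fei99} For all large $n$, some protocol elects a good leader with probability at least $\gamma_0$ against every $(n/3,0)$-adversary.
\item \cite{AN93,Ant06} For all $n$, some protocol has the property that a static adversary controlling any set $B$ makes the leader lie in $B$ with probability at most $C_0|B|/n$.
\end{enumerate}
\end{theorem}

\section{Coupling Two Adversaries}\label{sec:couple}

In this section we construct two attacks on a given protocol whose executions differ by a prescribed reweighting of the leaves. We first say how attacks are described.

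\begin{definition}[Ledger]
A \emph{ledger} $h$ assigns a number $h_i(v)\in(0,1]$ to each player $i$ and node $v$, so that $h_i$ changes from a node to its child only when $i$ is the speaker. For a node $v$ with speaker $i$ and children $x$, put
\[
\bar h(v)=\Big(\sum_x\frac{P_v(x)}{h_i(x)}\Big)^{-1},\qquad
Q^h_v(x)=\frac{\bar h(v)P_v(x)}{h_i(x)},\qquad
d^h(v)=h_i(v)-\bar h(v).
\]
The distributions $Q^h_v$ define a distribution $Q^h$ on leaves. Note that $\bar h(v)=\sum_xQ^h_v(x)h_i(x)$.
\end{definition}

\begin{lemma}\label{lem:realize}
Suppose that $d^h(v)\ge0$ for all $v$. Then some adversary makes the leaf have law $Q^h$. It statically corrupts each player $i$ independently with probability $1-h_i(\mathrm{root})$, and makes $\sum_vQ^h(v)d^h(v)$ adaptive corruptions in expectation.
\end{lemma}

We tie two ledgers together as follows.

\begin{definition}[Curve and placement]
Let $\theta\in\{0,1\}$. A \emph{$\theta$-curve} is a pair of continuous functions $h,k:(-\theta,1)\to(0,1]$, with $h$ non-increasing and $k$ non-decreasing, such that
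\[
k(\xi)-\theta h(\xi)=\xi,\qquad \lim_{\xi\to-\theta}k(\xi)=0,\qquad \lim_{\xi\to1}h(\xi)=0 .
\]
A \emph{placement from $\xi_0$} assigns a position $\xi_i(v)\in(-\theta,1)$ to each player and node. All positions equal $\xi_0$ at the root, and a player's position changes only when it speaks. A placement induces the ledgers $h_i(v)=h(\xi_i(v))$ and $k_i(v)=k(\xi_i(v))$.
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{thm:couple}
Fix a protocol, a $\theta$-curve, a point $\xi_0\in(-\theta,1)$, and a function $w$ from leaves to $[\delta,1]$, where $\delta>0$. There is a placement from $\xi_0$ such that
\begin{enumerate}
\item $d^k(v)=\theta\,d^h(v)$ at every internal node $v$, and
\item $Q^h(y)=Q^k(y)\,w(y)/Z$ at every leaf $y$, where $Z=\E_{Q^k}[w]$.
\end{enumerate}
\end{theorem}

To use it we need to compare the two executions at a single node. Fix a placement and an internal node $v$. Let $\xi$ be the speaker's position at $v$, and $\xi_x$ its position at the child $x$. For a function $f$ of the position, write $f_x=f(\xi_x)$. Let $p=Q^h_v$ and $q=Q^k_v$. Write $x\succ y$ if $\xi_x>\xi_y$, and put
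\[
r_{xy}=\frac{p_yq_x}{p_xq_y},\qquad \Delta(v)=\sum_{x\succ y}p_xq_y(1-r_{xy})^2 .
\]

\begin{lemma}\label{lem:pairs}
With this notation:
\begin{enumerate}
\item If $x\succ y$, then $h_y-h_x$ and $k_x-k_y$ both lie in $[0,1-r_{xy}]$.
\item For every function $f$ of the position, $\E_pf-\E_qf=\sum_{x\succ y}p_xq_y(1-r_{xy})(f_x-f_y)$.
\item $\Delta(v)\le4\min\{D(p\|q),D(q\|p)\}$.
\end{enumerate}
\end{lemma}

We prove the theorem first and then the two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:couple}]
The ratio $\rho=k/h$ is continuous and non-decreasing, with limits $0$ and $\infty$ at the two ends. If $\rho$ agrees at two points, then so do $k$ and $h$, and hence so does $\xi=k-\theta h$. Thus $\rho$ is an increasing homeomorphism onto $(0,\infty)$.

Let $S$ be any function from nodes to $[\delta,1]$ that equals $w$ on the leaves. We define a placement from the root downwards. If the speaker at $v$ has position $\xi$, we set
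\[
\xi_x=\rho^{-1}\big(t\,S(x)\big)\quad\text{for each child }x,
\]
where $t>0$ is chosen so that $\bar k(v)-\theta\bar h(v)=\xi$. This equation is equivalent to item 1.

We check that $t$ exists and is unique. As $t$ grows, no $k_x$ decreases, no $h_x$ increases, and every $k_x-\theta h_x$ strictly increases. A weighted harmonic mean is strictly increasing in each argument, so $\bar k(v)-\theta\bar h(v)$ is strictly increasing in $t$. It is also continuous, and tends to $-\theta$ as $t\to0$ and to $1$ as $t\to\infty$. So there is exactly one solution, and it depends continuously on $\xi$ and $S$. By induction on depth, the whole placement depends continuously on $S$.

Now define $S'(v)=\sum_xQ^k_v(x)S(x)$ at internal nodes and $S'=w$ at leaves. The map $S\mapsto S'$ is a continuous map of a cube to itself, so by Brouwer's theorem it has a fixed point $S$. For the corresponding placement, $Q^h_v(x)/Q^k_v(x)$ is proportional to $k_x/h_x=tS(x)$. Since $Q^h_v$ sums to $1$ and $\sum_xQ^k_v(x)S(x)=S(v)$, we get
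\[
Q^h_v(x)=Q^k_v(x)\,\frac{S(x)}{S(v)} .
\]
Multiplying along the path to a leaf $y$ gives $Q^h(y)=Q^k(y)w(y)/S(\mathrm{root})$. Summing over $y$ shows that $S(\mathrm{root})=Z$.
\end{proof}

\subsection{Proving the Two Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:realize}]
At a node $v$ whose speaker $i$ is still good, the adversary corrupts $i$ with probability $d^h(v)/h_i(v)$. A bad speaker sends $x$ with probability $Q^h_v(x)(1-h_i(x))/(1-\bar h(v))$.

We show by induction that $v$ is reached with probability $Q^h(v)$ and that, given this, the players $j$ are good independently with probabilities $h_j(v)$. Assume this at $v$. The speaker is newly corrupted with conditional probability $d^h(v)$, and afterwards is good with probability $\bar h(v)$. In particular, the rule for bad speakers is never used if $\bar h(v)=1$. Therefore
\[
\Pr[i\text{ is good and sends }x\mid v]=\bar h(v)P_v(x)=Q^h_v(x)h_i(x),
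\]
\[
\Pr[i\text{ is bad and sends }x\mid v]=Q^h_v(x)(1-h_i(x)).
\]
This step is independent of which other players are good, so the statement holds at $x$. Summing the corruption probabilities over all nodes gives the expected cost.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
By definition, $r_{xy}=(h_x/h_y)(k_y/k_x)$. If $x\succ y$, both factors are at most $1$, so both are at least $r_{xy}$. Item 1 follows because $h_y,k_x\le1$.

For item 2, write $\E_pf-\E_qf=\sum_{x,y}p_xq_y(f_x-f_y)$ and combine the terms $(x,y)$ and $(y,x)$.

For item 3, let $A=\sum_x\sqrt{p_xq_x}$. Using $1-r\le2(1-\sqrt r)$ and then Lagrange's identity,
\[
\Delta(v)\le4\sum_{x\succ y}\big(\sqrt{p_xq_y}-\sqrt{p_yq_x}\big)^2\le4(1-A^2)\le-8\ln A .
\]
By Jensen's inequality, $-2\ln A=-2\ln\E_p\sqrt{q/p}\le D(p\|q)$. The same holds with $p$ and $q$ exchanged.
\end{proof}

\section{Biasing Statically Resilient Protocols}\label{sec:bias}

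For an event $E$ and a set $B$ of players, consider the least probability of $E$ under a static adversary controlling $B$. Let $\alpha_\beta(E)$ be its expectation over a $\beta$-random set $B$. We will prove the following.

\begin{theorem}\label{thm:dichotomy}
Let $0<\beta\le1/2$, and let $E$ be an event in any protocol, with $\alpha=\alpha_\beta(E)>0$. Some adversary with no static corruptions forces $E$ with probability $1$, and its expected number of adaptive corruptions is at most
\[
\frac{32}{\beta}\,\ln\Big(1+\frac1\beta\Big)\,\ln\frac1\alpha .
\]
\end{theorem}

Before proving it, we deduce our main lower bound.

\begin{corollary}\label{cor:separate}
Let $1\le s\le n$, and let $\pi$ be an $(s,0,\gamma)$-resilient coin flipping protocol. Each outcome of $\pi$ can be forced with probability $1$ using at most
\[
A=64\,\frac ns\,\ln\Big(1+\frac{2n}s\Big)\ln\frac2\gamma
\]
adaptive corruptions in expectation. Hence $\pi$ is not $(0,a,\gamma)$-resilient for any $a>A/\gamma$.
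\end{corollary}

\begin{proof}
Let $\beta=s/(2n)$. By Markov's inequality, a $\beta$-random set has size at most $s$ with probability at least $1/2$. So $\alpha_\beta\ge\gamma/2$ for each outcome, and Theorem~\ref{thm:dichotomy} applies. Stopping the attack when it would exceed $a$ corruptions loses probability at most $A/a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
We choose a curve, apply Theorem~\ref{thm:couple}, and bound the drift of $h$.

\paragraph{Setup.} Let $T>0$ solve $(e^T-1)/T=1+1/\beta$. Since $(e^T-1)/T\ge e^{T/2}$, we have $T\le2\ln(1+1/\beta)$. Put $\sigma=\beta/T$ and $\xi_0=1-\beta$, and define
\[
c(\xi)=\sigma\,(e^z-1-z),\qquad\text{where } z=(\xi-\xi_0)_+/\sigma .
\]
The function $c$ is convex, non-decreasing and differentiable. It satisfies $c(\xi_0)=0$, $c(1)=1$, and
\begin{equation}\label{eq:ode}
\sigma\,c'(\xi)=c(\xi)+(\xi-\xi_0)_+ .
\end{equation}
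So $k(\xi)=\xi$ and $h(\xi)=1-c(\xi)$ form a $0$-curve. Fix $0<\delta<1$, and let $w$ be $1$ on $E$ and $\delta$ elsewhere. Take the placement from $\xi_0$ given by Theorem~\ref{thm:couple}.

\paragraph{The static adversary.} We have $d^k=0$ everywhere, and $k_i=1-\beta$ at the root. By Lemma~\ref{lem:realize}, a static adversary controlling a $\beta$-random set produces the law $Q^k$. Hence $Z\ge Q^k(E)\ge\alpha$, and so
\begin{equation}\label{eq:global}
Q^h(E)\ge1-\frac\delta\alpha,\qquad D(Q^h\|Q^k)=\E_{Q^h}\ln\frac wZ\le\ln\frac1\alpha .
\end{equation}

\paragraph{The drift at one node.} We claim that every internal node satisfies
\begin{equation}\label{eq:drift}
0\le d^h(v)\le4\Delta(v)/\sigma .
\end{equation}
We use the notation of Lemma~\ref{lem:pairs}. The identity $d^k(v)=0$ says that $\xi=\sum_yq_y\xi_y$. Also $d^h(v)=\E_pc-c(\xi)$. Lemma~\ref{lem:pairs}(2) and Jensen's inequality give $\E_pc\ge\E_qc\ge c(\xi)$, which is the lower bound.

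For the upper bound, convexity gives $c_x-c(\xi)\le c'_x\,(\xi_x-\xi)$. Therefore
\[
d^h(v)\le\sum_{x,y}p_xq_y\,c'_x\,(\xi_x-\xi_y)=\sum_{x\succ y}p_xq_y\,(c'_x-r_{xy}c'_y)(\xi_x-\xi_y).
\]
Fix $x\succ y$ and let $r=r_{xy}$. By Lemma~\ref{lem:pairs}(1), both $\xi_x-\xi_y$ and $c_x-c_y$ are at most $1-r$. Then \eqref{eq:ode} gives $c'_x-c'_y\le2(1-r)/\sigma$ and $c'_y\le2/\sigma$. Thus
\[
c'_x-rc'_y=(c'_x-c'_y)+(1-r)c'_y\le4(1-r)/\sigma ,
\]
and \eqref{eq:drift} follows.

\paragraph{The adaptive adversary.} Since $d^h\ge0$ and $h_i=1$ at the root, Lemma~\ref{lem:realize} gives an adversary with no static corruptions that produces $Q^h$. By \eqref{eq:drift}, Lemma~\ref{lem:pairs}(3), \eqref{eq:chain} and \eqref{eq:global}, its expected number of corruptions is
\[
\sum_vQ^h(v)d^h(v)\le\frac{16}\sigma D(Q^h\|Q^k)\le\frac{16T}\beta\ln\frac1\alpha ,
\]
which is within the claimed bound.

Finally, let $\delta\to0$. There are finitely many deterministic adversaries, and every adversary is a mixture of them. So the achievable pairs (probability of $E$, expected number of corruptions) form a closed set, and the bound is attained with $E$ having probability $1$.
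\end{proof}

\subsection{Combining Static and Adaptive Corruptions}

We now let both sides use both kinds of corruption.

\begin{theorem}\label{thm:mixed}
Let $0<\beta\le1/4$ and $0<\eps<1$. In every coin flipping protocol, some adversary forces some fixed outcome with probability at least $1-\eps$. It statically corrupts a $\beta$-random set and makes at most $\frac6\beta\ln\frac1\eps$ adaptive corruptions in expectation.
\end{theorem}

\begin{corollary}\label{cor:mixed}
If an $(s,a,\gamma)$-resilient protocol exists and $s+a\le n$, then $a(a+s)\le144\,n\ln(4/\gamma)/\gamma^2$.
\end{corollary}

\begin{proof}
We may assume $a\ge2$. Adaptive corruptions can be made at the root, so the protocol is $(s',a',\gamma)$-resilient for $s'=s+\lfloor a/2\rfloor\ge(s+a)/3$ and $a'=\lceil a/2\rceil$. Apply Theorem~\ref{thm:mixed} with $\beta=\gamma s'/(4n)$ and $\eps=\gamma/4$, and stop the attack if it would exceed either budget. The static budget is exceeded with probability at most $\gamma/4$. By resilience, the adaptive budget must be exceeded with probability at least $\gamma/2$. Markov's inequality then gives $6\ln(4/\gamma)/(\beta a')\ge\gamma/2$, that is, $a's'\le48n\ln(4/\gamma)/\gamma^2$.
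\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Define $c(\xi)=(\xi+4\beta)^2/(16\beta)$ for $|\xi|\le4\beta$, and $c(\xi)=\xi_+$ otherwise. Then $c$ is convex, $0\le c'\le1$, the derivative $c'$ is $\frac1{8\beta}$-Lipschitz, and $c(\xi)-c(-\xi)=\xi$. So $h(\xi)=1-c(\xi)$ and $k(\xi)=1-c(-\xi)$ form a $1$-curve, with $h(0)=k(0)=1-\beta$.

Let $w$ be $1$ on leaves with outcome $0$ and $\eps^2$ on the others. Take the placement from $0$ given by Theorem~\ref{thm:couple}. Fix a node $v$ and let $d=d^h(v)=d^k(v)$.

We first show that $d\ge0$. Let $\lambda=c'(\xi)\in[0,1]$. The function $(1-\lambda)h(y)+\lambda k(y)=1-c(y)+\lambda y$ is maximized at $y=\xi$. Harmonic means are at most arithmetic means, so
\[
(1-\lambda)\bar h(v)+\lambda\bar k(v)\le\sum_xP_v(x)\big((1-\lambda)h_x+\lambda k_x\big)\le(1-\lambda)h(\xi)+\lambda k(\xi).
\]
The right side minus the left side equals $d$.

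We next bound $d=\E_pc-c(\xi)$ from above. Let $m=\sum_xp_x\xi_x=\E_pk-\bar h(v)$. Since $\xi=\bar k(v)-\bar h(v)=\E_qk-\bar h(v)$, Lemma~\ref{lem:pairs} gives $0\le m-\xi\le\Delta(v)$. Hence $c(m)-c(\xi)\le\Delta(v)$. Moreover,
\[
\E_pc-c(m)\le\frac1{16\beta}\sum_xp_x(\xi_x-m)^2\le\frac1{16\beta}\sum_{x,y}p_xq_y(\xi_x-\xi_y)^2\le\frac{\Delta(v)}{2\beta}.
\]
The middle step holds because the mean minimizes the mean squared distance. The last holds because, for $x\succ y$, we have $p_yq_x\le p_xq_y$ and $\xi_x-\xi_y\le2(1-r_{xy})$. Altogether,
\[
d\le\frac{3}{4\beta}\Delta(v)\le\frac3\beta\min\{D(p\|q),D(q\|p)\}.
\]

Since $\eps^2\le w/Z\le\eps^{-2}$, both $D(Q^h\|Q^k)$ and $D(Q^k\|Q^h)$ are at most $2\ln(1/\eps)$. By Lemma~\ref{lem:realize} and \eqref{eq:chain}, each of $Q^h$ and $Q^k$ is produced by an adversary of the required kind. If $Z\ge\eps$, then outcome $1$ has probability at most $\eps^2/Z\le\eps$ under $Q^h$. Otherwise, outcome $0$ has probability at most $Z<\eps$ under $Q^k$.
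\end{proof}

\section{Constructing Protocols with Optimal Tradeoffs}\label{sec:construct}

In this section we match both lower bounds, starting with separate adversaries.

\begin{theorem}\label{thm:tournament}
There are constants $c,\gamma>0$ such that the following holds for all large $n$ and all $1\le s\le n/3$. Let $a=\lfloor c\min\{\sqrt n,\frac ns\log\frac ns\}\rfloor$. Some coin flipping protocol is both $(s,0,\gamma)$-resilient and $(0,a,\gamma)$-resilient.
\end{theorem}

\paragraph{Setting parameters.} Let $\beta=\max\{s/n,(\log n)/\sqrt n\}$. We may assume that $\beta$ is below any fixed constant. Otherwise $n/s$ is bounded, so $a=0$ for small $c$, and a leader from Theorem~\ref{thm:leader}(1) can flip the coin.

Let $\eta=1/3200$ and $L=\lfloor\frac12\log\frac1\beta\rfloor$. Let $N$ be a multiple of $2^L$ between $\eta^2L/(4\beta^2)$ and $\eta^2L/\beta^2$, and put $\tau=\sqrt{NL}$. Then
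\begin{equation}\label{eq:params}
3N\le n,\qquad \beta N\le\eta\tau,\qquad \frac{\eta L}{2\beta}\le\tau\le\eta\sqrt n .
\end{equation}
Take a forest of complete binary trees of height $L$ with $N$ leaves in all. We call its vertices \emph{seats}, and write $\ell(u)$ for the height of seat $u$. Each seat has a \emph{substitute}, and each non-leaf seat also has a \emph{referee}. There are fewer than $2N$ seats and fewer than $3N$ of these \emph{roles}.

\paragraph{Formal protocol.} The players speak one at a time.
\begin{enumerate}
\item Each of $n$ or $n-1$ players, whichever number is odd, sends a uniform bit. Let $M$ be the majority.
\item A leader is elected using Theorem~\ref{thm:leader}(1). It announces a uniformly random injection from roles to players.
\item The seats are processed from the bottom up, starting with the total $X=0$.
\begin{enumerate}
\item The occupant of a leaf is its substitute. At any other seat $u$, the referee picks one of the two children uniformly. That child's occupant becomes the occupant of $u$, unless it cashed out. In that case the substitute of $u$ becomes the occupant.
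\item The occupant of $u$ then \emph{cashes out} with probability $2^{-\ell(u)-1}$. If it does, $2^{\ell(u)}$ is added to $X$.
\end{enumerate}
\item Let $\mu$ be half the number of seats. Let $U=1$ if $X\ge\mu$ and $U=0$ otherwise. The output is $M\oplus U$.
\end{enumerate}

For the analysis, draw independent bits $\zeta_u$ with $\Pr[\zeta_u=1]=2^{-\ell(u)-1}$, hidden from the adversary, and let a good occupant of $u$ cash out exactly when $\zeta_u=1$. Call a seat \emph{bad} if its occupant is bad when it speaks there. Define
\[
X^*=\sum_u2^{\ell(u)}\zeta_u,\qquad Y^-=\sum_{u\text{ bad}}2^{\ell(u)}\zeta_u ,
\]
and let $Y^+$ be the amount actually cashed out at bad seats. Then $X^*-Y^-\le X\le X^*+Y^+$. We need two claims.

\begin{claim}\label{cl:down}
Fix any adversary and any outcome of steps 1 and 2. Let $R$ be the number of role holders who are bad at the end. Then $\E Y^-\le\E R$.
\end{claim}

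\begin{claim}\label{cl:up}
Fix a static adversary controlling at most $\beta n$ players, and any history ending in the election of a good leader. Then $\E Y^+\le8\beta N$.
\end{claim}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:tournament}]
The sum $X^*$ has mean $\mu$. There are $N2^{-\ell}$ seats of height $\ell$, each contributing variance at least $2^{\ell-2}$. So $X^*$ has standard deviation at least $\tau/2$. Each summand is at most $2^L\le\beta^{-1/2}$, which is $o(\tau)$ as $\beta\to0$. By Claim~\ref{cl:be}, each of the events $X^*>\mu+\tau/20$ and $X^*<\mu-\tau/20$ has probability at least $0.45$. Markov's inequality now gives
\begin{equation}\label{eq:U}
\E Y^-\le\tfrac{\tau}{400}\ \Longrightarrow\ \Pr[U=1]\ge0.4,\qquad
\E Y^+\le\tfrac{\tau}{400}\ \Longrightarrow\ \Pr[U=0]\ge0.4 .
\end{equation}

Consider an $(s,0)$-adversary. The leader is good with probability at least $\gamma_0$. Condition on any history ending in the election of a good leader; this fixes $M$. Then $\E R\le3\beta N$, so the two claims and \eqref{eq:params} give $\E Y^\pm\le8\beta N\le\tau/400$. By \eqref{eq:U}, each output has overall probability at least $0.4\gamma_0$.

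Now consider a $(0,a)$-adversary with $a\le\tau/400$. By Claim~\ref{cl:maj} and \eqref{eq:params}, each value of $M$ has probability at least $1/3$. Whatever happens in steps 1 and 2, we have $R\le a$. So $U=1$ has conditional probability at least $0.4$, by Claim~\ref{cl:down} and \eqref{eq:U}. Hence each output has probability at least $2/15$.

Finally, $\tau=\Omega(\frac1\beta\log\frac1\beta)=\Omega(\min\{\sqrt n,\frac ns\log\frac ns\})$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:down}]
Let $W$ be the number of bad seats. Whether $u$ is bad is settled before $\zeta_u$ is used, so $\E Y^-=\E W/2$.

Call a bad seat \emph{inherited} if its referee was good when it spoke and picked a bad child. A good referee picks a given child with probability $1/2$, so the expected number of inherited seats is at most $\E W/2$. Any other bad seat either has a bad referee or is the first bad seat of its occupant. Charge it to that referee or occupant. Distinct roles belong to distinct players, so nobody is charged twice. Hence $\E W\le\E W/2+\E R$.
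\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:up}]
First fix the injection. Let $e(u)$ be $1$ if the substitute of $u$ is bad and $0$ otherwise. Let $b(u)$ be the number of roles at proper ancestors of $u$ that are held by bad players, and put $\Phi(u)=2^{\ell(u)}3^{b(u)}$. Let $f(u)$ be the probability that $u$ is bad. Let $g(u)\le f(u)$ be the probability that $u$ is bad and its occupant cashes out there.

If $u$ has children $u_1,u_2$ of height $\ell$, we claim that
\begin{equation}\label{eq:potential}
\Phi(u)f(u)+\sum_{j}2^\ell g(u_j)\le\sum_j\Phi(u_j)f(u_j)+2\,e(u)\,3^{b(u)} .
\end{equation}
Suppose first that both role holders at $u$ are good. Then $f(u)=\frac12\sum_j(f(u_j)-g(u_j))$ and $\Phi(u)=2\Phi(u_j)$, so \eqref{eq:potential} follows from $\Phi(u_j)\ge2^\ell$.

Otherwise $b(u_j)\ge b(u)+1$, so $\Phi(u_j)\ge\Phi(u)+2^\ell$. For $u$ to be bad, either a child is bad, or the substitute is bad and a good occupant of a child cashed out. Hence $f(u)\le\sum_jf(u_j)+e(u)2^{-\ell}$. Since $2^{-\ell}\Phi(u)=2\cdot3^{b(u)}$, we again obtain \eqref{eq:potential}.

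At a leaf, $\Phi(u)f(u)=e(u)3^{b(u)}$. At a root, $2^Lg(u)\le\Phi(u)f(u)$. Summing \eqref{eq:potential} over the non-leaf seats therefore gives
\[
\sum_u2^{\ell(u)}g(u)\le2\sum_ue(u)\,3^{b(u)} .
\]

Now average over the injection. Any $t$ given roles all go to bad players with probability at most $\beta^t$. Write $3^{b(u)}$ as a product of at most $2L$ factors $1+2\cdot\one[\text{the role holder is bad}]$ and expand. This gives $\E[e(u)3^{b(u)}]\le\beta(1+2\beta)^{2L}\le2\beta$ for small $\beta$. There are fewer than $2N$ seats, so $\E Y^+\le8\beta N$.
\end{proof}

\subsection{Handling Both Kinds of Corruption at Once}

For the combined adversary, a majority vote among leaders is optimal.

\begin{theorem}\label{thm:groups}
There is a constant $c>0$ such that an $(s,a,1/5)$-resilient coin flipping protocol exists whenever $a\ge1$ and $a(a+s)\le cn$.
\end{theorem}

\begin{proof}
Let $m=10^4a^2+1$, which is at most $n$ for small $c$. Form $m$ disjoint groups of size $\lfloor n/m\rfloor\ge n/(2m)$. One after another, each group elects a leader using Theorem~\ref{thm:leader}(2), and that leader sends a uniform bit. The output is the majority of these bits.

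Fix the static set $B$. Call a group \emph{spoiled} if one of its members is ever adaptively corrupted, or if its leader lies in $B$. A group $G$ is spoiled for the second reason alone with probability at most $C_0|B\cap G|/|G|$. Indeed, a static adversary in this election can simulate the rest of the execution, giving up if an adaptive corruption in $G$ is requested. So the expected number of spoiled groups is at most $a+2C_0ms/n\le2a$ for small $c$.

With probability at least $7/8$, at most $16a$ groups are spoiled. Draw the $m$ bits in advance, hidden from the adversary; the leaders of unspoiled groups send them unchanged. By Claim~\ref{cl:maj}, each outcome has probability at least $\frac12-\frac{16}{100}-\frac18>\frac15$.
\end{proof}

\section{Delaying Byzantine Agreement}\label{sec:ba}

We now consider a synchronous point-to-point network in which every player has an input bit. In each round, a player tosses fresh coins from a finite set and sends every player a message determined by its state and coins. We may take its next state to be the list of messages it receives, since it can send its state and coins to itself. A state determines whether the player has decided, and on which bit. An execution \emph{succeeds in $r$ rounds} if by then all good players have decided on the same bit, and this bit is $o$ whenever all inputs are $o$.

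The adversary sees all states and all coins tossed so far. A \emph{strong} $(s,a)$-adversary may make its adaptive corruptions after seeing a round's coins and before that round's messages are delivered.

\begin{theorem}\label{thm:ba}
Let $1\le a\le s$ and $s+a<n/3$. Suppose that a protocol succeeds in $r\ge1$ rounds with probability at least $1/2$, for all inputs and all strong $(s,a)$-adversaries. Then
\[
r\,\ln\frac{5rn}s\ \ge\ \frac{as}{1536\,n}.
\]
\end{theorem}

By Markov's inequality, this also bounds the expected number of rounds of a protocol that never errs. We follow the outline of \cite{Efr26}: find a rare failure event by a chain argument \cite{FL82,CMS89}, and then force it. The new ingredient is a cheaper way to force. In a protocol tree, call an adversary \emph{strong} if it may see a good speaker's draw, then corrupt the speaker and replace the draw.

\begin{lemma}\label{lem:strong}
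Let $P$ be the honest law of the leaf in a protocol, let $Q$ be any distribution on leaves, and let $0<\beta\le1/2$. Some strong adversary produces the law $Q$. It statically corrupts a $\beta$-random set and makes at most $4D(Q\|P)/\beta$ adaptive corruptions in expectation.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ba}]
The bound is immediate if $s<2r$, so assume $s\ge2r$. Split the players into $m\le5rn/s$ groups of size at most $s/(2r)$.

Fix the coins of all players for $r$ rounds. A \emph{configuration} is a list of states, one per player. For each time $j\le r$ we define a sequence of $m^{j+1}+1$ configurations in which neighbors differ only within one group. At time $0$, we change the inputs from $0$ to $1$ one group at a time.

Given neighbors $C,C'$ at time $j$ that differ within the group $G$, define $C_0,\dots,C_m$ at time $j+1$ as follows. In $C_t$, the first $t$ groups receive the messages sent from $C'$, and the other groups receive those sent from $C$. Then $C_{t-1}$ and $C_t$ differ only within group $t$. Also, $C_0$ and $C_m$ are the fault-free successors of $C$ and $C'$, so these pieces join into one sequence.

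The messages sent from $C$ and $C'$ differ only for senders in $G$. Thus an adversary who can bring the good players to their states in $C$ can bring them to their states in $C_t$ by also controlling $G$. By induction, each index in the final sequence has a \emph{scenario} that realizes its configuration: an input vector, a set $F$ of at most $r$ groups, and a strategy for $F$. The inputs and $F$ do not depend on the coins, and the strategy uses only the coins tossed so far. For the first and last indices, we use the fault-free scenarios with all inputs $0$ and all inputs $1$.

Let $z$ be the number of states in a configuration that have decided $0$. Say that the first index \emph{fails} if $z<2n/3$, that the last fails if $z>n/3$, and that any other fails if $n/3<z<2n/3$. In each case the execution does not succeed, no matter which set of fewer than $n/3$ players is bad. Between neighbors $z$ changes by less than $n/3$, so for every choice of coins some index fails. Hence one fixed index fails on an event $E$ of probability at least $1/(m^{r+1}+1)\ge m^{-3r}$.

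View the coin tosses as a protocol tree, with the players in a fixed order within each round. Apply Lemma~\ref{lem:strong} with $Q=P(\cdot\mid E)$ and $\beta=s/(16n)$. Run the scenario of the fixed index on the resulting coins; a player whose coins were replaced acts as if it had tossed the replacements. This execution never succeeds.

The set $F$ has at most $s/2$ players, so the static budget is exceeded with probability at most $1/8$. The expected number of adaptive corruptions is at most $192\,(n/s)\,r\ln m$. If the claimed inequality were false, this would be less than $a/8$. The attack would then respect both budgets with probability at least $3/4$, and stopping it when it does not would contradict the hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:strong}]
As in Lemma~\ref{lem:realize}, we maintain that the players are good independently given the transcript. Each is initially good with probability $1-\beta$. Consider a node $v$ whose speaker is good with probability $h$, and let $g_x=\min\{hP_v(x),Q_v(x)\}$.

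If a good speaker draws $x$, the adversary lets the draw stand with probability $g_x/(hP_v(x))$, and otherwise corrupts the speaker. A bad speaker, new or old, sends $x$ with probability proportional to $Q_v(x)-g_x$. Then $x$ is sent with probability $Q_v(x)$. Given $x$, the speaker is good with probability $h_x=\min\{1,hu_x\}$, where $u_x=P_v(x)/Q_v(x)$.

Below, expectations are over $x\sim Q_v$. Let $\nu=1-\E u_x\ge0$ be the mass of $P_v$ outside the support of $Q_v$. The probability of a new corruption at $v$ is $d=h\nu+\E(hu_x-1)_+$.

Let $c$ be the convex function with $c(0)=0$ and $c'(y)=\min\{1,(y-1+\beta)_+/\beta\}$. Its slope is $1$ beyond $y=1$, so $d+\E c(h_x)=h\nu+\E c(hu_x)$. Since $0\le c'\le1$ and $c'$ is $\frac1\beta$-Lipschitz,
\[
c(hu)\le c(h)+c'(h)\,h\,(u-1)+\tfrac1\beta\min\{(u-1)^2,|u-1|\}.
\]
The linear term has non-positive expectation. The minimum is at most $4(u-1-\ln u)$, because $u-1-\ln u\ge(u-1)^2/(2\max\{1,u\})$. Finally, $D(Q_v\|P_v)=\nu+\E[u_x-1-\ln u_x]$. Therefore
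\[
d+\E c(h_x)-c(h)\le\tfrac4\beta D(Q_v\|P_v).
\]
Multiply by $Q(v)$ and sum over $v$. For each player the terms in $c$ telescope, starting from $c(1-\beta)=0$ and ending at a non-negative value. The lemma follows from \eqref{eq:chain}.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

With rounds and message lengths unrestricted, our bounds determine both static--adaptive tradeoffs for coin flipping up to constant factors. They do not narrow the gaps in round complexity for purely static adversaries studied in \cite{CGRS25}. We also have not matched Theorem~\ref{thm:ba} with a protocol for general $s$ and $a$.

In the protocol of Theorem~\ref{thm:tournament}, a player may speak at $\Theta(\log(1/\beta))$ levels, and the logarithmic gain comes from this.

\begin{question}
What is the best tradeoff between static and adaptive resilience if every player speaks at most $k$ times?
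\end{question}

Our attacks on coin flipping come from a fixed point over the whole protocol tree, so they are not efficient.

\begin{question}
If the protocol has public coins and runs in polynomial time, can one of the two adversaries behind Theorem~\ref{thm:dichotomy} be approximated in polynomial time?
\end{question}

\begin{thebibliography}{CGRS25}
\small
\bibitem[AL93]{AL93} M. Ajtai and N. Linial. The influence of large coalitions. \emph{Combinatorica} 13(2), 1993.
\bibitem[AM95]{AM95} R. Aumann and M. Maschler. \emph{Repeated Games with Incomplete Information}. MIT Press, 1995.
\bibitem[AN93]{AN93} N. Alon and M. Naor. Coin-flipping games immune against linear-sized coalitions. \emph{SIAM J. Comput.} 22(2), 1993.
\bibitem[Ant06]{Ant06} S. Antonakopoulos. Fast leader-election protocols with bounded cheaters' edge. STOC 2006.
\bibitem[BL85]{BL85} M. Ben-Or and N. Linial. Collective coin flipping, robust voting schemes and minima of Banzhaf values. FOCS 1985.
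\bibitem[BN00]{BN00} R. Boppana and B. Narayanan. Perfect-information leader election with optimal resilience. \emph{SIAM J. Comput.} 29(4), 2000.
\bibitem[CG26]{CG26} E. Chattopadhyay and M. Gurumukhani. A resolution of Friedgut's conjecture on influential coalitions. arXiv:2609.16401, 2026.
\bibitem[CGRS25]{CGRS25} E. Chattopadhyay, M. Gurumukhani, N. Ringach and R. Servedio. Improved bounds for coin flipping, leader election, and random selection. arXiv:2504.01856, 2025.
\bibitem[CMS89]{CMS89} B. Chor, M. Merritt and D. Shmoys. Simple constant-time consensus protocols in realistic failure models. \emph{J. ACM} 36(3), 1989.
\bibitem[Dod00]{Dod00} Y. Dodis. Impossibility of black-box reduction from non-adaptively to adaptively secure coin-flipping. ECCC TR00-039, 2000.
\bibitem[Dod01]{Dod01} Y. Dodis. New imperfect random source with applications to coin-flipping. ICALP 2001.
\bibitem[DP25]{DP25} F. Dufoulon and G. Pandurangan. Improved Byzantine agreement under an adaptive adversary. PODC 2025.
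\bibitem[Efr26]{Efr26} Y. Efron. Settling the round complexity of Byzantine agreement against a full-information, adaptive adversary. arXiv:2607.14413, 2026.
\bibitem[EMM20]{EMM20} O. Etesami, S. Mahloujifar and M. Mahmoody. Computational concentration of measure: optimal bounds, reductions, and more. SODA 2020.
\bibitem[Fei99]{Fei99} U. Feige. Noncryptographic selection protocols. FOCS 1999.
\bibitem[FL82]{FL82} M. Fischer and N. Lynch. A lower bound for the time to assure interactive consistency. \emph{Inform. Process. Lett.} 14(4), 1982.
\bibitem[GKP15]{GKP15} S. Goldwasser, Y. Tauman Kalai and S. Park. Adaptively secure coin-flipping, revisited. ICALP 2015.
\bibitem[GPV06]{GPV06} S. Goldwasser, E. Pavlov and V. Vaikuntanathan. Fault-tolerant distributed computing in full-information networks. FOCS 2006.
\bibitem[HK20]{HK20} I. Haitner and Y. Karidi-Heller. A tight lower bound on adaptively secure full-information coin flip. FOCS 2020; arXiv:2005.01565.
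\bibitem[KKL88]{KKL88} J. Kahn, G. Kalai and N. Linial. The influence of variables on Boolean functions. FOCS 1988.
\bibitem[KKR18]{KKR18} Y. Tauman Kalai, I. Komargodski and R. Raz. A lower bound for adaptively-secure collective coin-flipping protocols. DISC 2018.
\bibitem[LLS89]{LLS89} D. Lichtenstein, N. Linial and M. Saks. Some extremal problems arising from discrete control processes. \emph{Combinatorica} 9(3), 1989.
\bibitem[RSZ02]{RSZ02} A. Russell, M. Saks and D. Zuckerman. Lower bounds for leader election and collective coin-flipping in the perfect information model. \emph{SIAM J. Comput.} 31(6), 2002.
\bibitem[RZ01]{RZ01} A. Russell and D. Zuckerman. Perfect information leader election in $\log^*n+O(1)$ rounds. \emph{J. Comput. Syst. Sci.} 63(4), 2001.
\bibitem[Sak89]{Sak89} M. Saks. A robust noncryptographic protocol for collective coin flipping. \emph{SIAM J. Discrete Math.} 2(2), 1989.
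\end{thebibliography}

\end{document}
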